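\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\R}{\mathbb R}
\newcommand{\U}{\mathcal U}
\newcommand{\Ch}{\mathsf{Ch}}
\newcommand{\cl}{\mathsf{Cl}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\up}{{\uparrow}}

\begin{document}

\title[Injective spaces of continuous functions]{If $C(X)$ is an injective Banach space, then $X$ is a Stone space}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For a compact Hausdorff space $X$, the uniform completion of the de Vries power of $\R$ by $X$ is Dilworth's algebra of normal functions. The space $C(X)$ is complemented in this algebra exactly when it is an injective Banach space. We prove that this forces $X$ to be totally disconnected, so that $C(X)$ is already the completion of a Boolean power. This settles a question left open by the work of Amir, of Isbell and Semadeni, and of Wolfe. No bound on the projection constant and no chain condition is assumed.

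The result follows from an isomorphic counterpart of Gleason's theorem on projective spaces. If $C(X)$ is $\lambda$-injective, then $X$ is partitioned into finitely many locally closed sets, over each of which every continuous surjection from a compact Hausdorff space onto $X$ has continuous local sections. The number of these sets is bounded in terms of $\lambda$ alone.
\end{abstract}

\maketitle

\section{Introduction}

For a compact Hausdorff space $X$, the \emph{Boolean power} of $\R$ by $X$ is the algebra $FC(X)$ of continuous functions $X\to\R$ with finite image. It is uniformly dense in $C(X)$ exactly when $X$ is a \emph{Stone space}, that is, when $X$ is totally disconnected. To reach the remaining spaces, Bezhanishvili, Marra, Morandi, and Olberding \cite{BMMO} replaced clopen sets by regular open sets and introduced the \emph{de Vries power} $FN(X)$, which consists of the finitely valued normal functions. Its uniform completion is Dilworth's algebra $N(X)$ of bounded normal functions \cite{Dil}. We thus have three Banach algebras
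\[
\overline{FC(X)}\subseteq C(X)\subseteq N(X).
\]
The second inclusion is an equality exactly when $X$ is extremally disconnected (compare \cite[Cor.~3.6]{BMMO}), and then so is the first. It is natural to ask what happens when the second inclusion merely splits. Must the first still be an equality?

This is a classical question about Banach spaces. We recall that a Banach space $V$ is \emph{$\lambda$-injective} if each operator $T$ from a subspace of a Banach space into $V$ extends to the whole space with norm at most $\lambda\|T\|$, and \emph{injective} if it is $\lambda$-injective for some $\lambda$. The space $C(X)$ is complemented in $N(X)$ iff it is injective. So the question is:
\begin{quote}
If $C(X)$ is injective, is $X$ totally disconnected?
\end{quote}

The isometric case is completely understood. By the theorems of Nachbin, Goodner, and Kelley \cite{Nac,Goo,Kel}, $C(X)$ is $1$-injective iff $X$ is extremally disconnected, and by Gleason's theorem \cite{Gle} this holds iff every continuous surjection from a compact Hausdorff space onto $X$ has a continuous section. Amir \cite{Ami62} and Isbell and Semadeni \cite{IS} showed that $\lambda$-injectivity with $\lambda<2$ still implies extremal disconnectedness. For larger $\lambda$ it does not: identifying two nonisolated points of $\beta\mathbb N$ gives a counterexample. In general, if $C(X)$ is injective, then $X$ has no nontrivial convergent sequences and has a dense open extremally disconnected subset \cite{Ami62,IS,Ami64}. Neither condition rules out a continuum inside $X$. Ditor \cite{Dit} obtained lower bounds for the norms of projections onto subalgebras. Wolfe \cite{Wol74,Wol78} studied the topology of $X$ further, and for $\lambda<3$ described the spaces that occur under the countable chain condition. We refer to \cite{ACCGM16} for a survey of the area. To the best of our knowledge, the question above has remained open.

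The main goal of this article is to answer it affirmatively (Theorem~\ref{stone}). We do so by extending Gleason's theorem to arbitrary constants. We prove that if $C(X)$ is $\lambda$-injective, then $X$ has a partition into finitely many locally closed sets such that every continuous surjection from a compact Hausdorff space onto $X$ has continuous local sections over each of them (Theorem~\ref{main}). The number of sets depends only on $\lambda$ (Corollary~\ref{uniform}). Consequently, every injective space $C(X)$ is the completion of a Boolean power.

The difficulty is the following. A projection onto $C(X)$ provides sections whose values are measures rather than points. If these measures have atoms, one can hope to follow the atoms. But they may be atomless, and such sections are compatible with connectedness, as is shown by Milutin's map from the Cantor set onto $[0,1]$ (see \cite{Pel}). We therefore use more than a single projection. Injectivity of $C(X)$ makes an entire resolution of $C(X)$ contractible. A zigzag through this resolution, with a nonlinear truncation at each step, produces new measures that are forced to have atoms. The zigzag must have finite length, and we secure this by an induction on the norms of the measures that represent the projection.

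Several ingredients come from elsewhere. The use of lower semicontinuity of the norm together with irreducible maps goes back to \cite{IS,Ami64,Dit}. The exactness of our resolution is a semi-simplicial form of \cite[Thm.~3.3]{Sch}, and we include a proof. The cone construction is the usual one from the method of acyclic carriers, and the truncation is modeled on the quasi-linear maps of Kalton and Peck \cite{KP}.

The plan of the article is as follows. Section~2 relates injectivity to normal functions and collects some facts about operators. In Section~3 we build the resolution and contract it. Section~4 contains the zigzag argument. In Section~5 we introduce atomic subsets of $X$, construct local sections over them, and show that $X$ itself is atomic. In Section~6 we deduce the main theorems and their consequences for Boolean and de Vries powers.

\section{Normal functions and projections}

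In this section, and for the rest of the article, $X$ is a nonempty compact Hausdorff space. Scalars are real, operators are bounded and linear, measures are signed Radon measures, and convergence of measures is weak$^*$ convergence.

\begin{notation}
\begin{enumerate}
\item[]
\item A \emph{Stonean space} is an extremally disconnected compact Hausdorff space.
\item A \emph{space over $X$} is a compact Hausdorff space $Y$ with a continuous map to $X$, not necessarily onto. This map is always written $\pi$, and $Y_x=\pi^{-1}(x)$ is the fiber over $x$.
\item For an operator $T:C(Y)\to C(Z)$ and $z\in Z$, we write $T_z$ for the measure $v\mapsto (Tv)(z)$ on $Y$.
\end{enumerate}
\end{notation}

We use two results of Gleason \cite{Gle}. First, a continuous map from a Stonean space into $X$ lifts through every continuous surjection from a compact Hausdorff space onto $X$. Second, each compact Hausdorff space $D$ has a \emph{Gleason cover}. This is a Stonean space $G$ with a continuous surjection $G\to D$ that is \emph{irreducible}, meaning that no proper closed subset of $G$ maps onto $D$.

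Let $G$ be the Gleason cover of $X$. By \cite{Dil}, $N(X)$ may be identified with $C(G)$ in such a way that $f\in C(X)$ corresponds to $f\circ\pi$. We give $N(X)$ the resulting Banach algebra structure. Then $FN(X)$ corresponds to the dense subalgebra $FC(G)$ (see \cite[Rem.~8.10]{BMMO}).

\begin{proposition}\label{equiv}
The following conditions are equivalent.
\begin{enumerate}
\item $C(X)$ is injective.
\item For each continuous surjection $\varphi:Z\to X$ with $Z$ compact Hausdorff, $\{f\circ\varphi:f\in C(X)\}$ is complemented in $C(Z)$.
\item $C(X)$ is complemented in $N(X)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1)$\Rightarrow$(2), extend the identity operator of $C(X)$ to $C(Z)$. For (2)$\Rightarrow$(3), take $Z=G$. Finally, $C(G)$ is $1$-injective, and complemented subspaces of injective spaces are injective. This gives (3)$\Rightarrow$(1).
\end{proof}

We will need to restrict operators to fibers, and hence to apply them to discontinuous functions. For an operator $T:C(Y)\to C(Z)$ and a bounded Borel function $v$ on $Y$, we set $(Tv)(z)=\int v\,dT_z$. Call $T$ \emph{regular} if it is a difference of positive operators.

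\begin{lemma}\label{borel}
\begin{enumerate}
\item[]
\item If $T:C(Y)\to C(Z)$ and $S:C(Z)\to C(Z')$ are regular and $v$ is a bounded Borel function on $Y$, then $Tv$ is a bounded Borel function and $S(Tv)=(ST)v$.
\item Let $\Gamma$ be a discrete space. Each operator $T:C(Y)\to C(\beta\Gamma)$ is regular, and there is a positive operator $|T|$ of the same norm such that $|Tv|\le|T|(|v|)$ for all bounded Borel $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume that $S$ and $T$ are positive. Let $v$ be the characteristic function of an open set. It is the supremum of the directed family of continuous $f$ with $0\le f\le v$, and integration against a positive Radon measure preserves suprema of bounded directed families of continuous functions. Therefore, $Tv=\sup Tf$ is lower semicontinuous and $S(Tv)=\sup STf=(ST)v$. The monotone class theorem gives the general case.

(2) For $v\in C(Y)$, let $|T|v$ be the continuous extension of the bounded function $\gamma\mapsto\int v\,d|T_\gamma|$ on $\Gamma$. The operators $|T|+T$ and $|T|-T$ are positive because $\Gamma$ is dense. Thus, $T$ is regular and $|T_z|\le|T|_z$ for every $z\in\beta\Gamma$.
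\end{proof}

\section{A resolution by Stonean spaces}

In this section we resolve $C(X)$ by spaces of the form $\ell_\infty(\Gamma)$. It will be essential that each differential is a finite signed sum of composition operators.

\begin{definition}
Let $E_{-1}=X$. Let $\Gamma_0$ be the set $X$ with the discrete topology, let $E_0=\beta\Gamma_0$, and let $d_0:E_0\to X$ extend the identity. For $n\ge1$, call $(\sigma_0,\dots,\sigma_n)\in E_{n-1}^{n+1}$ \emph{compatible} if
\[
d_i\sigma_j=d_{j-1}\sigma_i\qquad(0\le i<j\le n).
\]
Let $\Gamma_n$ be the discrete space of all compatible tuples, let $E_n=\beta\Gamma_n$, and let $d_i:E_n\to E_{n-1}$, for $0\le i\le n$, be the continuous extension of the $i$th projection.
\end{definition}

The identities $d_id_j=d_{j-1}d_i$, for $i<j$, hold on $\Gamma_n$ and hence on $E_n$. So all composites $E_n\to X$ of maps $d_i$ agree, and $E_n$ is a Stonean space over $X$ with $\pi d_i=\pi$. For a scalar or vector valued function $f$ on $E_{n-1}$, define a function on $E_n$ by
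\[
\delta f=\sum_{i=0}^n(-1)^i f\circ d_i .
\]
Then $\delta\delta=0$, and $\delta$ commutes with multiplication by functions on $X$.

\begin{lemma}\label{exact}
The complex $0\to C(X)\to C(E_0)\to C(E_1)\to\cdots$ is exact.
\end{lemma}

\begin{proof}
Exactness at $C(X)$ is clear. If $f\in C(E_0)$ and $\delta f=0$, then $f$ is constant on fibers, so it comes from $C(X)$.

Let $n\ge1$, and let $f\in C(E_n)$ satisfy $\delta f=0$ and $\|f\|\le1$. It is enough to find $g\in C(E_{n-1})$ with $\|g\|\le1$ and $\|f-\delta g\|\le1/2$, since we can then iterate and sum a geometric series. For this it suffices to find, for each $x\in X$, a continuous $g$ on $(E_{n-1})_x$ with $\|g\|\le 1$ and $|f-\delta g|<1/2$ on $(E_n)_x$. Indeed, such a $g$ extends to $E_{n-1}$ by Tietze's theorem, the inequality persists over a neighborhood of $x$, and the extensions can be glued by a partition of unity on $X$.

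Fix $x$ and write $F_i=(E_i)_x$, so that $F_{-1}=\{x\}$. We choose equivalence relations $\sim$ on $F_n,F_{n-1},\dots,F_0$, in this order, each with finitely many classes, all clopen. On $F_n$ we require that $f$ vary by less than $1/(2n+4)$ on each class. Given the relation on $F_i$, where $i\ge1$, we choose the one on $F_{i-1}$ so that:
\begin{itemize}
\item[$(*)$] if $\tau_0,\dots,\tau_{i+1}\in F_i$ and $d_j\tau_l\sim d_{l-1}\tau_j$ for all $j<l$, then there is $\tau\in F_{i+1}$ with $d_j\tau\sim\tau_j$ for all $j$.
\end{itemize}
This is possible by compactness. The tuples satisfying the conclusion form an open set that contains all compatible tuples. As the relation on the Stone space $F_{i-1}$ varies, the tuples satisfying the hypothesis form a directed family of closed sets, whose intersection is the set of compatible tuples. For $i=0$ the conclusion of $(*)$ holds for all pairs in $F_0$.

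Next we construct locally constant maps $k_i:F_i\to F_{i+1}$, for $-1\le i\le n$, such that for $i\ge0$,
\begin{equation}\label{cone-k}
d_0k_i\sigma\sim\sigma,\qquad d_{j+1}k_i\sigma\sim k_{i-1}d_j\sigma\quad(0\le j\le i).
\end{equation}
Let $k_{-1}(x)$ be any point of $F_0$. Given $\sigma\in F_i$, put $\tau_0=\sigma$ and $\tau_{j+1}=k_{i-1}d_j\sigma$. If $i\ge1$, this tuple satisfies the hypothesis of $(*)$. For, $d_0\tau_l\sim d_{l-1}\sigma=d_{l-1}\tau_0$ when $l\ge1$, and for $1\le j<l$,
\[
d_j\tau_l\sim k_{i-2}d_{j-1}d_{l-1}\sigma=k_{i-2}d_{l-2}d_{j-1}\sigma\sim d_{l-1}\tau_j .
\]
So a point $k_i\sigma$ satisfying \eqref{cone-k} exists. The classes of the $\tau_j$ are locally constant functions of $\sigma$, so $k_i$ can be chosen locally constant.

Set $g=f\circ k_{n-1}$. By \eqref{cone-k}, the $n+2$ terms of $f(\sigma)-\delta g(\sigma)$ differ from the corresponding terms of $\delta f(k_n\sigma)=0$ by less than $1/(2n+4)$ each. Thus, $|f-\delta g|<1/2$ on $F_n$.
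\end{proof}

\begin{proposition}\label{contraction}
If $C(X)$ is injective, then there are a projection $P$ of $C(E_0)$ onto $C(X)$ and operators $h_n:C(E_{n+1})\to C(E_n)$, $n\ge0$, such that
\[
h_0\delta=1-P,\qquad \delta h_{n-1}+h_n\delta=1\quad(n\ge1).
\]
These identities also hold on bounded Borel functions.
\end{proposition}

\begin{proof}
Let $K_n$ be the kernel of $\delta$ in $C(E_n)$, so that $K_0=C(X)$. If $K_n$ is injective, then $C(E_n)=K_n\oplus L_n$ for a closed subspace $L_n$, which is injective because $C(E_n)=\ell_\infty(\Gamma_n)$ is. By Lemma~\ref{exact} and the open mapping theorem, $\delta$ maps $L_n$ isomorphically onto $K_{n+1}$, so $K_{n+1}$ is injective. We obtain such decompositions for all $n$. Let $P$ be the projection onto $K_0$, and let $h_n$ be the projection onto $K_{n+1}$ followed by $(\delta|_{L_n})^{-1}$. The identities follow, and they extend to Borel functions by Lemma~\ref{borel}.
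\end{proof}

\begin{notation}\label{mu}
When $C(X)$ is injective, we fix $P$ and the $h_n$. For $x\in X$, we let $\mu_x$ be the measure $v\mapsto (Pv)(x)$ on $E_0$. It depends continuously on $x$, and its image under $\pi$ is the point mass at $x$. In particular,
\begin{equation}\label{mass}
|\mu_x|\bigl((E_0)_x\bigr)\ge1 .
\end{equation}
Viewing $P$ as an operator on $C(E_0)$, we have $P_t=\mu_{\pi(t)}$. Hence $Pv$ is constant on each fiber for every bounded Borel function $v$.
\end{notation}

\begin{lemma}\label{limit}
The function $x\mapsto\|\mu_x\|$ is lower semicontinuous. If $x_i\to x$ is a net in $X$ and $|\mu_{x_i}|\to\rho$, then
\[
\bigl\|\rho-|\mu_x|\bigr\|=\lim\|\mu_{x_i}\|-\|\mu_x\|.
\]
\end{lemma}

\begin{proof}
The norm is weak$^*$ lower semicontinuous. Passing to the limit in $|\mu_{x_i}|\ge\pm\mu_{x_i}$ gives $\rho\ge|\mu_x|$, and $\rho(E_0)=\lim\|\mu_{x_i}\|$.
\end{proof}

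\section{Concentration on finite sets}

In this section we assume that $C(X)$ is injective. We also fix integers $r\ge0$ and $m\ge1$, and a topological sum
\[
Y=Y_1\sqcup\dots\sqcup Y_r\sqcup Y_\infty
\]
of Stone spaces over $X$ with the following property:
\begin{itemize}
\item[(F)] for each $x\in X$, either $1\le|(Y_j)_x|\le m$ for some $j\le r$, or $(Y_\infty)_x\ne\varnothing$.
\end{itemize}
Let $M=rm+1$. We will construct a positive operator whose measures over $x$ charge either $(Y_\infty)_x$ or a subset of $Y_x$ of bounded size.

\begin{notation}
Let $\U$ be a finite partition of $Y$ into clopen sets. We write $\Ch_n$ for the space of real oriented $n$-chains of the full simplex with vertex set $\U$, and $\partial$ for the boundary map. Here $\Ch_{-1}=\R$, and $\partial:\Ch_0\to\R$ is the sum of the coordinates. Choosing an orientation of each simplex gives a basis of $\Ch_n$, and $|z|$ is the $\ell_1$-norm in this basis. Thus, $|\partial z|\le(n+1)|z|$ on $\Ch_n$. For $y_0,\dots,y_n\in Y$, we let $[y_0,\dots,y_n]\in\Ch_n$ be the oriented simplex spanned by the members of $\U$ containing these points. It is $0$ if two of those members coincide.
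\end{notation}

\begin{lemma}\label{cones}
For each $n\ge0$ there are a set $\Pi_n$ with $(n+1)!$ elements and, for $p\in\Pi_n$, signs $\sgn(p)$ and continuous maps $\varphi_p:E_n\to Y^{n+1}$, such that the following hold.
\begin{enumerate}
\item All entries of $\varphi_p(\sigma)$ lie in $Y_{\pi(\sigma)}$.
\item If $p\in\Pi_M$, then each $\varphi_p(\sigma)$ has two equal entries or an entry in $Y_\infty$.
\item For every partition $\U$, the locally constant functions
\[
c_n:E_n\to\Ch_n,\qquad c_n(\sigma)=\sum_{p\in\Pi_n}\sgn(p)[\varphi_p(\sigma)],
\]
satisfy $\partial c_0=1$ and $\partial c_n=\delta c_{n-1}$ for $n\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $x\in X$ choose $s(x)\in Y_x$ as follows. If $1\le|(Y_j)_x|\le m$ for some $j\le r$, take $s(x)$ in such a fiber. Otherwise, take $s(x)\in(Y_\infty)_x$. Let $\Pi_0$ have one element, with sign $1$, whose map is the continuous extension of $s:\Gamma_0\to Y$. For $n\ge1$, let $\Pi_n=\{0,\dots,n\}\times\Pi_{n-1}$ and $\sgn(i,p)=(-1)^i\sgn(p)$, and let $\varphi_{(i,p)}$ be the continuous extension of
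\[
\Gamma_n\to Y^{n+1},\qquad \sigma\mapsto\bigl(s(\pi(\sigma)),\varphi_p(d_i\sigma)\bigr).
\]

(1) This holds on $\Gamma_n$ by induction, and on $E_n$ by continuity.

(2) Fix $j\le r$. We show by induction on $n$ that, for $p\in\Pi_n$, the tuple $\varphi_p(\sigma)$ has at most $m$ distinct entries in $Y_j$. This is clear for $n=0$. Since $Y_j$ is open in $Y$, the condition is closed in $\sigma$, so we may take $\sigma\in\Gamma_n$. Let $x=\pi(\sigma)$. If $s(x)\in Y_j$, then $|(Y_j)_x|\le m$, and (1) applies. If $s(x)\notin Y_j$, then the entries in $Y_j$ are those of a tuple $\varphi_{p'}(d_i\sigma)$ with $p'\in\Pi_{n-1}$, and the inductive hypothesis applies. Consequently, a tuple with no entry in $Y_\infty$ has at most $rm<M+1$ distinct entries.

(3) Put $c_{-1}=1$ on $E_{-1}$, so that $\partial c_0=1=\delta c_{-1}$. Let $n\ge1$ and $\sigma\in\Gamma_n$. By induction, $z=\delta c_{n-1}(\sigma)$ satisfies $\partial z=\delta\delta c_{n-2}(\sigma)=0$. By construction, $c_n(\sigma)$ is the cone over $z$ with apex $[s(\pi(\sigma))]$. Hence $\partial c_n(\sigma)=z$. The identity extends to $E_n$ by continuity.
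\end{proof}

The next lemma allows us to discard the small coordinates of a chain in a way that is almost additive.

\begin{lemma}\label{trunc}
Let $0<\eta\le1$ and $\theta>0$. There are $\tau>0$ and an odd $2$-Lipschitz function $\psi:\R\to\R$ such that:
\begin{enumerate}
\item $\psi(u)$ lies between $0$ and $u$; it is $0$ if $|u|\le\tau$, and it is $u$ if $|u|\ge\theta$.
\item $\bigl|\psi\bigl(\sum_{i=1}^k u_i\bigr)-\sum_{i=1}^k\psi(u_i)\bigr|\le(k+1)\eta\sum_{i=1}^k|u_i|$ for all $u_1,\dots,u_k\in\R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g(w)=\max\{0,\min\{1,1+\eta(w-\log\theta)\}\}$, and set $\psi(u)=u\,g(\log|u|)$ and $\psi(0)=0$. Then (1) holds with $\tau=\theta e^{-1/\eta}$, and $0\le\psi'\le1+\eta$ almost everywhere. For (2), we may assume that $S=\sum|u_i|>0$. If $0<|u|\le S$, then
\[
|\psi(u)-u\,g(\log S)|\le\eta|u|\log(S/|u|)\le\eta S.
\]
Apply this to each $u_i$ and to their sum. The linear terms cancel.
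\end{proof}

We are ready for the main result of this section.

\begin{theorem}\label{key}
There are a positive operator $\Theta:C(Y)\to C(E_0)$ and an integer $q\ge1$ with the following property. For each $x\in X$ there is a nonempty set $J_x\subseteq Y_x$ with at most $q$ points such that
\[
\Theta_t\bigl(J_x\cup(Y_\infty)_x\bigr)\ge1\qquad\text{for all }t\in(E_0)_x.
\]
\end{theorem}

\begin{proof}
We begin with the choices that must not depend on $x$. Let $V^n:C(Y)\to C(E_n)$ be the positive operator for which $(V^nv)(\sigma)$ is the sum of the values of $v$ at all entries of all $\varphi_p(\sigma)$, $p\in\Pi_n$, counted with multiplicity. Define positive operators $\Theta^n:C(Y)\to C(E_n)$ and $H:C(Y)\to C(E_0)$ by
\begin{gather*}
\Theta^{M-1}=V^{M-1},\qquad \Theta^n=V^n+(n+1)|h_n|\Theta^{n+1}\quad(0\le n\le M-2),\\
H=|h_0||h_1|\cdots|h_{M-1}|V^M.
\end{gather*}
Put
\[
L=\max\{1,\|h_0\|,\dots,\|h_{M-1}\|\},\qquad \kappa=M(2ML)^M,\qquad \varepsilon=\frac1{8\kappa}.
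\]
Let $B_{M-1}=M!$ and $B_n=(n+1)!+(n+2)LB_{n+1}$ for $0\le n\le M-2$, and let $B=\max_n B_n$. Let $q_{M-1}=M!$. For $n=M-2,\dots,0$ in turn, let $\psi_n$ and $\tau_n$ be given by Lemma~\ref{trunc} for
\[
\eta=\frac{\varepsilon}{M(M+1)B},\qquad\theta=\frac{\varepsilon}{q_{n+1}},
\]
and set $q_n=(n+1)!+(n+2)\lceil B/\tau_n\rceil$. We show that
\[
\Theta=2\Theta^0+8\kappa H\qquad\text{and}\qquad q=q_0
\]
are as required.

Fix $x\in X$ and a finite clopen partition $\U$ of $Y$. We work with bounded Borel functions on the $E_n$, with values in the spaces $\Ch_k$, that vanish off the fiber over $x$. Operators and the $\psi_n$ are applied coordinatewise, so operators commute with $\partial$. Let $\chi$ be the characteristic function of the fiber over $x$, and put $\tilde h_nf=\chi\cdot h_nf$. Multiplication by $\chi$ commutes with $\delta$. So for such functions $f$, Proposition~\ref{contraction} gives
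\begin{equation}\label{local}
\tilde h_0\delta f=f-\chi\cdot Pf,\qquad \delta\tilde h_{n-1}f+\tilde h_n\delta f=f\quad(n\ge1).
\end{equation}
Moreover, $|\tilde h_nf|\le|h_n|(|f|)$ pointwise by Lemma~\ref{borel}(2). We replace the functions $c_n$ of Lemma~\ref{cones} by $\chi c_n$. The relations $\partial c_n=\delta c_{n-1}$ are preserved, and $\partial c_0=1$ on $(E_0)_x$.

Define $a_n:E_n\to\Ch_n$ and $b_n:E_n\to\Ch_{n+1}$ by downward induction:
\[
a_{M-1}=c_{M-1},\qquad b_n=\tilde h_na_{n+1},\qquad a_n=c_n-\partial\psi_n(b_n)\quad(0\le n\le M-2).
\]
Then $\partial a_n=\partial c_n$. As $|c_n|\le(n+1)!$, induction gives $|a_n|\le B_n$ and $|b_n|\le B_n$. Each value of $\psi_n(b_n)$ has at most $B/\tau_n$ nonzero coordinates, so each value of $a_n$ has at most $q_n$ nonzero coordinates.

\begin{claim}\label{almost}
There is $z\in\Ch_0$ such that for all $t\in(E_0)_x$,
\[
|a_0(t)-z|\le\kappa\bigl(\varepsilon+H_t((Y_\infty)_x)\bigr).
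\]
\end{claim}

\begin{proof}[Proof of Claim:]
By Lemma~\ref{cones}(1) and (2), each nonzero term of $c_M(\sigma)$ comes from a tuple with an entry in $(Y_\infty)_x$. Since $\delta a_{M-1}=\partial c_M$ and $M+1\le2M$, we get
\begin{equation}\label{top}
|\delta a_{M-1}(\sigma)|\le 2M\,V^M_\sigma((Y_\infty)_x)\qquad(\sigma\in E_M).
\end{equation}
Let $0\le n\le M-2$. From $\delta c_n=\partial c_{n+1}=\partial a_{n+1}$ we obtain
\[
\delta a_n=\partial\bigl(a_{n+1}-\delta\psi_n(b_n)\bigr).
\]
We estimate the expression in parentheses in three steps. First, the values of $a_{n+1}$ have at most $q_{n+1}$ nonzero coordinates, and $\psi_n$ changes each of them by at most $\varepsilon/q_{n+1}$. So
\[
|a_{n+1}-\psi_n(a_{n+1})|\le\varepsilon.
\]
Second, $\delta b_n=a_{n+1}-\tilde h_{n+1}\delta a_{n+1}$ by \eqref{local}, and $\psi_n$ is $2$-Lipschitz. So
\[
|\psi_n(a_{n+1})-\psi_n(\delta b_n)|\le2|h_{n+1}|(|\delta a_{n+1}|).
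\]
Third, each value of $\delta b_n$ is a signed sum of $n+2\le M$ chains of norm at most $B$, and $\psi_n$ is odd. Summing the inequality of Lemma~\ref{trunc}(2) over the coordinates gives
\[
|\psi_n(\delta b_n)-\delta\psi_n(b_n)|\le(M+1)\eta MB=\varepsilon.
\]
As $\partial$ has norm at most $M$ on $\Ch_{n+1}$, it follows that
\begin{equation}\label{step}
|\delta a_n|\le2M\varepsilon+2M|h_{n+1}|(|\delta a_{n+1}|).
\end{equation}
Let $z$ be the constant value of $Pa_0$ on $(E_0)_x$. For $t\in(E_0)_x$, we use \eqref{local}, then \eqref{step} repeatedly, and finally \eqref{top}, to get
\[
|a_0(t)-z|\le|h_0|(|\delta a_0|)(t)\le\sum_{k=1}^{M-1}(2ML)^k\varepsilon+(2M)^MH_t((Y_\infty)_x).
\]
This proves the claim.
\end{proof}

\begin{claim}\label{dominate}
For $U\in\U$ and $t\in(E_0)_x$, the $U$-coordinate of $a_0(t)$ has absolute value at most $\Theta^0_t(U\cap Y_x)$.
\end{claim}

\begin{proof}[Proof of Claim:]
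For a chain $u$, let $w(u)$ be the sum of the absolute values of its coordinates at the simplices having $U$ as a vertex. Then $w(\psi_n(u))\le w(u)$, and $w(\partial u)\le(n+1)w(u)$ for $u\in\Ch_{n+1}$. Also, $w(\tilde h_nf)\le|h_n|(w(f))$ pointwise. Let $v$ be the characteristic function of $U\cap Y_x$. By Lemma~\ref{cones}(1), $w(c_n)\le V^nv$. Therefore, $w(a_{M-1})\le\Theta^{M-1}v$, and
\[
w(a_n)\le V^nv+(n+1)|h_n|(w(a_{n+1}))\qquad(0\le n\le M-2).
\]
By downward induction and Lemma~\ref{borel}(1), $w(a_n)\le\Theta^nv$. Now take $n=0$.
\end{proof}

To finish the proof, let
\[
R=\{t\in(E_0)_x:H_t((Y_\infty)_x)<\varepsilon\}.
\]
This set does not depend on $\U$. If $t\in(E_0)_x$ is not in $R$, then $\Theta_t((Y_\infty)_x)\ge8\kappa\varepsilon=1$. So if $R$ is empty, any one-point subset of $Y_x$ serves as $J_x$.

Suppose that $t_0\in R$. By Claim~\ref{almost}, $|a_0(t)-a_0(t_0)|\le4\kappa\varepsilon=1/2$ for all $t\in R$. The coordinates of $a_0(t_0)$ have sum $1$, and at most $q$ of them are nonzero. Let $O_\U$ be the union of the members of $\U$ at which they are nonzero. For $t\in R$, the coordinates of $a_0(t)$ at these members have sum at least $1/2$. Thus, by Claim~\ref{dominate},
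\begin{equation}\label{half}
\Theta^0_t(O_\U)\ge1/2\qquad(t\in R).
\end{equation}
Claim~\ref{dominate} also shows that each of these members meets $Y_x$. Choose a point of $Y_x$ in each, and list the chosen points, with repetitions if necessary, as an element $\mathbf y_\U$ of $(Y_x)^q$.

The partitions $\U$ are directed by refinement. Let $J_x$ be the set of entries of a cluster point of the net $(\mathbf y_\U)$, and let $O$ be a clopen subset of $Y$ containing $J_x$. There is a partition $\U$ that refines $\{O,Y\setminus O\}$ and for which all entries of $\mathbf y_\U$ lie in $O$. Then $O_\U\subseteq O$, so $\Theta^0_t(O)\ge1/2$ for all $t\in R$ by \eqref{half}. By regularity of the measures, $\Theta^0_t(J_x)\ge1/2$. Hence $\Theta_t(J_x)\ge1$ for all $t\in R$.
\end{proof}

\section{Atomic subsets}

In this section we continue to assume that $C(X)$ is injective, but $Y$ is no longer fixed. We show that atoms give rise to spaces with finite fibers, and that, through Theorem~\ref{key}, spaces with finite fibers give rise to atoms over a larger part of $X$.

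For a space $Y$ over $X$ and a positive operator $\Theta:C(Y)\to C(E_0)$, let $\Psi_x$ be the positive measure on $Y$ given by
\[
\int v\,d\Psi_x=\int\Theta v\,d|\mu_x|\qquad(v\in C(Y)).
\]

\begin{definition}
A subset $S$ of $X$ is \emph{atomic} if there are a Stonean space $Y$ over $X$ and a positive operator $\Theta:C(Y)\to C(E_0)$ such that for each $x\in S$ there is $y\in Y_x$ with $\Psi_x(\{y\})\ge1$. We say that $(Y,\Theta)$ \emph{witnesses} that $S$ is atomic.
\end{definition}

The empty set is atomic. By forming the topological sum of the spaces and adding the operators, we see that the union of two atomic sets is atomic.

\begin{proposition}\label{covering}
Let $(Y,\Theta)$ witness that $S$ is atomic. There are pairwise disjoint locally closed subsets $T_1,\dots,T_r$ of $X$ whose union contains $S$, and closed subsets $Y_1,\dots,Y_r$ of $Y$, such that each
\[
\pi:Y_j\cap\pi^{-1}(T_j)\to T_j
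\]
is a covering map with a constant, finite, nonzero number of sheets.
\end{proposition}

\begin{proof}
Let $\nu(x)=\|\Theta\|\,\|\mu_x\|$. This function is bounded and lower semicontinuous, and $\|\Psi_x\|\le\nu(x)$.

\begin{claim}\label{usc}
Let $x_i\to x$ be a net in $X$, let $y\in Y$, and let $F_i$ be finite subsets of $Y$ such that every neighborhood of $y$ contains $F_i$ eventually. Then
\[
\Psi_x(\{y\})-\nu(x)\ge\limsup\bigl(\Psi_{x_i}(F_i)-\nu(x_i)\bigr).
\]
\end{claim}

\begin{proof}[Proof of Claim:]
Pass to a subnet along which the upper limit is a limit and $|\mu_{x_i}|$ converges to some $\rho$. Let $v$ be the characteristic function of a clopen neighborhood $O$ of $y$. By Lemma~\ref{limit},
\[
\limsup\Psi_{x_i}(F_i)\le\int\Theta v\,d\rho\le\Psi_x(O)+\lim\nu(x_i)-\nu(x).
\]
Now take the infimum over $O$.
\end{proof}

Let $\alpha(x)=\sup\{\Psi_x(\{y\}):y\in Y_x\}$, with $\alpha(x)=0$ if $Y_x$ is empty. The supremum is attained whenever it is positive. The function $\alpha-\nu$ is upper semicontinuous. To see this, let $x_i\to x$ with $\alpha(x_i)-\nu(x_i)\ge u$. If $\alpha(x_i)=0$ cofinally, then $\alpha(x)-\nu(x)\ge-\nu(x)\ge u$ because $\nu$ is lower semicontinuous. Otherwise, choose $y_i\in Y_{x_i}$ attaining $\alpha(x_i)$, pass to a subnet converging to some $y\in Y_x$, and apply Claim~\ref{usc}.

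It follows that the nonempty sets of the form
\[
T=\Bigl\{x:\tfrac k8<\nu(x)\le\tfrac{k+1}8,\ \ \tfrac l8\le\alpha(x)-\nu(x)<\tfrac{l+1}8\Bigr\}\qquad(k,l\in\mathbb Z)
\]
make up a finite partition of $X$ into locally closed sets. On each of them, $\nu$ varies by less than $1/8$ and $\alpha$ by less than $1/4$. Fix such a $T$ that meets $S$, and let $b=\inf_T\alpha$. Then $b\ge3/4$, and $\alpha\le b+1/4$ on $T$. Let $Z$ be the closure in $Y$ of
\[
\{y\in\pi^{-1}(T):\Psi_{\pi(y)}(\{y\})\ge b\}.
\]
For $x\in T$, the fiber $Z_x$ is nonempty, and by Claim~\ref{usc} each $y\in Z_x$ satisfies $\Psi_x(\{y\})\ge b-1/8$. Thus, the sizes of these fibers are bounded.

We next show that $\pi$ is locally injective on $Z\cap\pi^{-1}(T)$. If not, there are $x\in T$, $y\in Z_x$, a net $(x_i)$ in $T$, and points $y_i\ne y_i'$ in $Z_{x_i}$ with $y_i\to y$ and $y_i'\to y$. Applying Claim~\ref{usc} to $F_i=\{y_i,y_i'\}$ gives
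\[
\alpha(x)\ge\Psi_x(\{y\})\ge2\bigl(b-\tfrac18\bigr)-\tfrac18\ge b+\tfrac38,
\]
a contradiction.

Let $x\in T$ and $Z_x=\{y_1,\dots,y_n\}$. Choose disjoint clopen neighborhoods $O_1,\dots,O_n$ of these points such that $\pi$ is injective on each $O_k\cap Z\cap\pi^{-1}(T)$. By compactness, $x$ has a neighborhood $U$ such that $Z_{x'}\subseteq O_1\cup\dots\cup O_n$ for all $x'\in U$. Therefore, $|Z_{x'}|\le n$ for $x'\in U\cap T$. So the size of the fiber is upper semicontinuous on $T$, and
\[
T^{(n)}=\{x'\in T:|Z_{x'}|=n\}
\]
is locally closed. Over $U\cap T^{(n)}$, each $O_k\cap Z$ contains exactly one point of each fiber. Since $\pi:O_k\cap Z\to X$ is a closed map, its restriction to the preimage of $U\cap T^{(n)}$ is a homeomorphism onto $U\cap T^{(n)}$. Thus, $Z$ is an $n$-sheeted covering over $T^{(n)}$. The finitely many nonempty sets $T^{(n)}$, with the corresponding sets $Z$, are as required.
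\end{proof}

For $a\in\R$, let $W_a=\{x\in X:\|\mu_x\|>a\}$. This set is open by Lemma~\ref{limit}.

\begin{proposition}\label{induction}
If $W_a$ is atomic, then so is $W_{a-1/2}$.
\end{proposition}

\begin{proof}
Let $D=X\setminus W_a$, and let $S=\{x\in D:\|\mu_x\|>a-1/2\}$. It suffices to prove that $S$ is atomic, and we may assume that $S\ne\varnothing$. Apply Proposition~\ref{covering} to $W_a$. This gives closed subsets $Y_1,\dots,Y_r$ of a Stonean space $Y'$ over $X$, and an integer $m\ge1$, such that each $x\in W_a$ satisfies $1\le|(Y_j)_x|\le m$ for some $j$. Let $Y_\infty$ be the Gleason cover of the compact space $D$. Then $Y=Y_1\sqcup\dots\sqcup Y_r\sqcup Y_\infty$ satisfies (F). Let $\Theta$, $q$, and the sets $J_x$ be given by Theorem~\ref{key}, and let $\Psi_x$ be the measures associated with $\Theta$.

Fix $x\in S$ and $y_0\in(Y_\infty)_x$. Since $Y_\infty\to D$ is irreducible, for each clopen neighborhood $V$ of $y_0$ in $Y_\infty$ there is a point of $D$ whose entire fiber lies in $V$. We obtain a net $(x_i)$ in $D$ such that every neighborhood of $y_0$ contains $(Y_\infty)_{x_i}$ eventually. In particular, $x_i\to x$. List each $J_{x_i}$ as a $q$-tuple, with repetitions if necessary. After passing to a subnet, these tuples converge to some $(y_1,\dots,y_q)\in(Y_x)^q$, and $|\mu_{x_i}|$ converges to some $\rho$. As $x_i\in D$ and $x\in S$, Lemma~\ref{limit} gives
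\[
\bigl\|\rho-|\mu_x|\bigr\|\le a-\|\mu_x\|<1/2.
\]

Let $O$ be a clopen subset of $Y$ containing $y_0,\dots,y_q$, and consider the continuous function $u(t)=\min\{1,\Theta_t(O)\}$ on $E_0$. Eventually $O$ contains $J_{x_i}\cup(Y_\infty)_{x_i}$, and then $u=1$ on $(E_0)_{x_i}$. By \eqref{mass}, $\int u\,d|\mu_{x_i}|\ge1$ eventually, so $\int u\,d\rho\ge1$. Since $0\le u\le1$, it follows that
\[
\Psi_x(O)\ge\int u\,d|\mu_x|\ge1/2.
\]
By regularity, $\Psi_x(\{y_0,\dots,y_q\})\ge1/2$. Hence $\Psi_x$ has an atom of mass at least $1/(2q+2)$ in $Y_x$.

Finally, $Y$ is a closed subspace of the sum $\widehat Y$ of $Y_\infty$ and $r$ copies of $Y'$, which is a Stonean space over $X$. The space $\widehat Y$ and the operator $v\mapsto(2q+2)\Theta(v|_Y)$ witness that $S$ is atomic.
\end{proof}

\begin{corollary}\label{atomic}
The space $X$ is atomic.
\end{corollary}

\begin{proof}
The set $W_{\|P\|}$ is empty, hence atomic, and $W_a=X$ for $a<1$ by \eqref{mass}. Apply Proposition~\ref{induction} finitely many times.
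\end{proof}

\section{Local sections and Boolean powers}

In this final section $X$ is again an arbitrary compact Hausdorff space. We prove the two main theorems and then return to Boolean and de Vries powers.

\begin{definition}
A subset $T$ of $X$ is \emph{locally projective in $X$} if for each continuous surjection $\varphi:Z\to X$ with $Z$ compact Hausdorff, each point of $T$ has a neighborhood $U$ in $T$ on which there is a continuous map $s:U\to Z$ with $\varphi\circ s=\mathrm{id}_U$.
\end{definition}

\begin{theorem}\label{main}
If $C(X)$ is injective, then $X$ has a finite partition into locally closed sets that are locally projective in $X$.
\end{theorem}

\begin{proof}
By Corollary~\ref{atomic} and Proposition~\ref{covering}, there are a Stonean space $Y$ over $X$ and a partition of $X$ into locally closed sets $T_1,\dots,T_r$ such that $\pi:Y\to X$ has continuous local sections over each $T_j$. Let $\varphi:Z\to X$ be a continuous surjection with $Z$ compact Hausdorff. By Gleason's theorem, there is a continuous $\gamma:Y\to Z$ with $\varphi\circ\gamma=\pi$. Composing the local sections of $\pi$ with $\gamma$ gives local sections of $\varphi$.
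\end{proof}

\begin{theorem}\label{stone}
If $C(X)$ is injective, then $X$ is a Stone space.
\end{theorem}

\begin{proof}
Suppose that $X$ has a closed connected subset $K$ with more than one point. Let $T_1,\dots,T_r$ be the partition given by Theorem~\ref{main}. The sets $K\cap T_j$ are locally closed in $K$, and a locally closed set with empty interior is nowhere dense. So some $K\cap T_j$ has nonempty interior in $K$. Consequently, the Gleason cover $G\to X$ has a continuous section on a nonempty open subset $U$ of $K$. A section is an embedding, so $U$ is zero-dimensional. It is also locally compact, and hence has a basis of compact open sets. One of these is a nonempty proper subset of $K$, and it is clopen in $K$. This contradiction shows that all components of $X$ are singletons.
\end{proof}

\begin{corollary}\label{uniform}
For each $\lambda\ge1$ there is an integer $r(\lambda)$ such that, whenever $C(X)$ is $\lambda$-injective, the partition in Theorem~\ref{main} can be chosen with at most $r(\lambda)$ members.
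\end{corollary}

\begin{proof}
If not, there are spaces $X_n$ with $C(X_n)$ $\lambda$-injective that have no such partition with at most $n$ members. Let $X$ be the Stone--\v Cech compactification of their topological sum. Then $C(X)$ is the $\ell_\infty$-sum of the $C(X_n)$, so it is $\lambda$-injective. Theorem~\ref{main} gives a partition of $X$ with, say, $r$ members. Since $X_r$ is clopen in $X$, a surjection $Z\to X_r$ extends to a surjection $Z\sqcup(X\setminus X_r)\to X$. So the partition restricts to one of the same kind on $X_r$, a contradiction.
\end{proof}

\begin{corollary}
If a commutative $C^*$-algebra is injective as a complex Banach space, then its spectrum is totally disconnected.
\end{corollary}

\begin{proof}
Adjoining a unit preserves injectivity, so we may assume that the algebra is $C(X,\mathbb C)$. Let $G$ be the Gleason cover of $X$, and let $Q$ be a projection of $C(G,\mathbb C)$ onto $C(X,\mathbb C)$. Then $v\mapsto\operatorname{Re}Qv$ projects $C(G)$ onto $C(X)$. Now apply Proposition~\ref{equiv} and Theorem~\ref{stone}.
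\end{proof}

We recall from \cite{BMMO} that for a totally ordered integral domain $A$, the de Vries power $FN(X,A)$ consists of the finitely valued $f:X\to A$ for which each $f^{-1}(\up a)$ is regular open. Its proximity is given by $f\prec g$ iff $\cl(f^{-1}(\up a))\subseteq g^{-1}(\up a)$ for all $a\in A$. The Boolean power $FC(X,A)$ consists of the locally constant functions.

\begin{corollary}
Suppose that $C(X)$ is complemented in the uniform completion $N(X)$ of the de Vries power of $\R$ by $X$.
\begin{enumerate}
\item $C(X)$ is the uniform completion of the Boolean power of $\R$ by $X$.
\item For each totally ordered integral domain $A$ and all $f\prec g$ in $FN(X,A)$, there is $k\in FC(X,A)$ with $f\prec k\prec g$. Thus, $FN(X,A)$ is zero-dimensional in the sense of \cite[Rem.~8.8]{BMMO}.
\end{enumerate}
\end{corollary}

\begin{proof}
By Proposition~\ref{equiv} and Theorem~\ref{stone}, $X$ is a Stone space. So (1) follows from the Stone--Weierstrass theorem. For (2), let $a_0<\dots<a_n$ include all values of $f$ and $g$. Choose clopen sets $U_i$ with $\cl(f^{-1}(\up a_i))\subseteq U_i\subseteq g^{-1}(\up a_i)$. Then $U_0=X$, and after replacing $U_i$ by $U_0\cap\dots\cap U_i$ we may assume that the $U_i$ decrease. Put $U_{n+1}=\varnothing$, and let $k$ take the value $a_i$ on $U_i\setminus U_{i+1}$.
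\end{proof}

\begin{remark}
\begin{enumerate}
\item[]
\item The space $X$ is locally projective in itself iff it is extremally disconnected. One implication is Gleason's theorem. For the other, local sections of the Gleason cover make $X$ locally a retract of an extremally disconnected space, and extremal disconnectedness is local and passes to retracts. So the case of a single piece in Theorem~\ref{main} is exactly the $1$-injective case. More pieces may be needed. If $X$ is obtained by identifying two nonisolated points of $\beta\mathbb N$, then $C(X)$ is a hyperplane of $\ell_\infty$, hence injective, while $X$ is not extremally disconnected.
\item The condition in Theorem~\ref{main} is necessary but not sufficient. A convergent sequence with its limit is the union of two discrete locally closed sets, and its space of continuous functions is not injective.
\item Theorem~\ref{stone} fails if the extension property is required only for operators on subspaces of separable spaces. The remainder $X=\beta[0,\infty)\setminus[0,\infty)$ is an infinite connected $F$-space \cite{GJ}, and $C(X)$ is $1$-separably injective for every compact $F$-space $X$ \cite{ACCGM13}.
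\end{enumerate}
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ami62} D.~Amir, \emph{Continuous functions' spaces with the bounded extension property}, Bull. Res. Council Israel Sect. F \textbf{10F} (1962), 133--138.

\bibitem{Ami64} D.~Amir, \emph{Projections onto continuous function spaces}, Proc. Amer. Math. Soc. \textbf{15} (1964), 396--402.

\bibitem{ACCGM13} A.~Avil\'es, F.~Cabello S\'anchez, J.~M.~F.~Castillo, M.~Gonz\'alez, and Y.~Moreno, \emph{On separably injective Banach spaces}, Adv. Math. \textbf{234} (2013), 192--216.

\bibitem{ACCGM16} A.~Avil\'es, F.~Cabello S\'anchez, J.~M.~F.~Castillo, M.~Gonz\'alez, and Y.~Moreno, \emph{Separably injective Banach spaces}, Lecture Notes in Mathematics, vol.~2132, Springer, 2016.

\bibitem{BMMO} G.~Bezhanishvili, V.~Marra, P.~J.~Morandi, and B.~Olberding, \emph{De Vries powers: A generalization of Boolean powers for compact Hausdorff spaces}, J. Pure Appl. Algebra \textbf{219} (2015), 3958--3991. Statement numbers refer to the arXiv version of November 2013.

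\bibitem{Dil} R.~P.~Dilworth, \emph{The normal completion of the lattice of continuous functions}, Trans. Amer. Math. Soc. \textbf{68} (1950), 427--438.

\bibitem{Dit} S.~Z.~Ditor, \emph{Averaging operators in $C(S)$ and lower semicontinuous sections of continuous maps}, Trans. Amer. Math. Soc. \textbf{175} (1973), 195--208.

\bibitem{GJ} L.~Gillman and M.~Jerison, \emph{Rings of continuous functions}, Van Nostrand, Princeton, 1960.

\bibitem{Gle} A.~M.~Gleason, \emph{Projective topological spaces}, Illinois J. Math. \textbf{2} (1958), 482--489.

\bibitem{Goo} D.~B.~Goodner, \emph{Projections in normed linear spaces}, Trans. Amer. Math. Soc. \textbf{69} (1950), 89--108.

\bibitem{IS} J.~R.~Isbell and Z.~Semadeni, \emph{Projection constants and spaces of continuous functions}, Trans. Amer. Math. Soc. \textbf{107} (1963), 38--48.

\bibitem{KP} N.~J.~Kalton and N.~T.~Peck, \emph{Twisted sums of sequence spaces and the three space problem}, Trans. Amer. Math. Soc. \textbf{255} (1979), 1--30.

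\bibitem{Kel} J.~L.~Kelley, \emph{Banach spaces with the extension property}, Trans. Amer. Math. Soc. \textbf{72} (1952), 323--326.

\bibitem{Nac} L.~Nachbin, \emph{A theorem of the Hahn--Banach type for linear transformations}, Trans. Amer. Math. Soc. \textbf{68} (1950), 28--46.

\bibitem{Pel} A.~Pe{\l}czy\'nski, \emph{Linear extensions, linear averagings, and their applications to linear topological classification of spaces of continuous functions}, Dissertationes Math. \textbf{58} (1968).

\bibitem{Sch} P.~Scholze, \emph{Lectures on condensed mathematics}, notes on joint work with D.~Clausen, University of Bonn, 2019.

\bibitem{Wol74} J.~Wolfe, \emph{Injective Banach spaces of type $C(T)$}, Israel J. Math. \textbf{18} (1974), 133--140.

\bibitem{Wol78} J.~Wolfe, \emph{Injective Banach spaces of continuous functions}, Trans. Amer. Math. Soc. \textbf{235} (1978), 115--139.

\end{thebibliography}

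\end{document}
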